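# Vertical trisecants and topological pseudo-isotopies of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ohta and Watanabe bounded the rank of the smooth mapping class group of $M\times I$, for $M$ a spherical 3-manifold, from below by the dimension of a space of decorated theta graphs. We detect this whole space by an integer-valued invariant of *topological* pseudo-isotopies, for *every* compact oriented 3-manifold. We also obtain strictly larger rank bounds for many spherical manifolds, including all lens spaces $L(n,q)$ with $n\ge3$.

## 1. Introduction

Let $Y$ be a compact connected oriented 3-manifold, $\pi=\pi_1Y$ and $I=[0,1]$. The groups $\mathrm{Diff}_\partial(Y\times I)$ and $\mathrm{Homeo}_\partial(Y\times I)$ of automorphisms fixing the boundary have abelian $\pi_0$. The subscripts $0$ and $PI$ denote their subgroups of elements homotopic, respectively pseudo-isotopic, to the identity rel boundary. The pseudo-isotopy groups $C(Y)$ and $C^{\rm Top}(Y)$ consist of the diffeomorphisms and homeomorphisms of $Y\times I$ fixing $Y\times0\cup\partial Y\times I$. Put
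$$\mathcal A(\pi)=(\Lambda^3\mathbb Q[\pi])_{(\pi\times\pi)\rtimes\mathbb Z_2},\qquad r(\pi)=\dim\mathcal A(\pi),$$
where $\pi\times\pi$ acts by two-sided translation and $\mathbb Z_2$ by inversion.

### Previous results

* For spherical $M$, Ohta and Watanabe [OW, Theorem 1.1 and Proposition 4.3] proved that $\pi_0\mathrm{Diff}_0(M\times I)$ has rank at least $r(\pi)$. They computed $r=27$ for the Poincaré sphere and $r=p_3(n-6)$ for $L(n,q)$. Here $p_3(m)$ counts partitions of $m$ into at most three parts. Their invariant uses the smooth structure and gives no conclusion about topological isotopy.
* For infinite $\pi$, Lin, Xie and Zhang [LXZ], extending Budney and Gabai [BG], proved that $\pi_0\mathrm{Diff}_{PI}(Y\times I)\to\pi_0\mathrm{Homeo}_{PI}(Y\times I)$ has image of infinite rank. They also proved that $\pi_0C(Y)$ and $\pi_0C^{\rm Top}(Y)$ contain abelian subgroups of infinite rank. Their proof treats different classes of 3-manifolds separately and excludes finite $\pi$.
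* Kwasik and Schultz [KS] found topological pseudo-isotopies of certain 3-manifolds that are detected by block homeomorphisms. Theta classes are invisible there [OW, §1].

Other recent work does not give rank bounds for spherical $M$. The Hatcher–Wagoner invariants of [GN] are then torsion. The free summands of [Cha] require a disc with a dual sphere in the boundary. The exotic diffeomorphism of $S^4$ in [KPT] has order two.

### New results

Let $T(\pi)$ be the set of triples of distinct elements of $\pi$, modulo $(a,b,c)\sim(gah,gbh,gch)$. In $\mathbb Z[T(\pi)]$, a symbol $[a,b,c]$ with a repeated entry means $0$.

**Theorem A.** *For every compact connected oriented 3-manifold $Y$ there is a homomorphism*
$$\lambda:\pi_0C^{\rm Top}(Y)\to\mathbb Z[T(\pi)]$$
*with the following property. For all $g_1,g_2,g_3\in\pi$, theta-graph surgery gives an element $\theta(g_1,g_2,g_3)\in\mathrm{Diff}_{PI}(Y\times I)$ with*
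$$\lambda(\theta(g_1,g_2,g_3))=\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\Big([g_{\sigma1},g_{\sigma2},g_{\sigma3}]+[g_{\sigma1}^{-1},g_{\sigma2}^{-1},g_{\sigma3}^{-1}]\Big).\tag{1}$$

**Corollary B.** *The group $\pi_0\mathrm{Diff}_{PI}(Y\times I)$ contains a free abelian group $\mathbb Z^{r(\pi)}$ that injects into the abelianization of $\pi_0C^{\rm Top}(Y)$. In both the smooth and topological categories:*

1. *the mapping class group of $Y\times I$ rel boundary, and its $0$ and $PI$ subgroups, have a direct summand $\mathbb Z^{r(\pi)}$;*
2. *$\pi_0$ of the pseudo-isotopy groups of $Y$ and of $Y\times I$ surject onto $\mathbb Z^{r(\pi)}$.*

*Moreover $r(\pi)\ge1$ if $|\pi|\ge6$, and $r(\pi)=\infty$ if $\pi$ is infinite.*

This contains the bound of [OW] and the infinite-rank results of [LXZ].

For $M=S^3/\pi$, let $c(\pi)$ be the number of pairs $\{\chi,\bar\chi\}$ of non-real irreducible characters of $\pi$. Let $e(M)$ be the number of these pairs occurring in $\mathbb R^4\otimes\mathbb C$.

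**Theorem C.** *Let $M$ be a spherical 3-manifold.*

1. *The image of $\pi_0\mathrm{Diff}_0(M\times I)$ in $\pi_0\mathrm{Homeo}_\partial(M\times I)$ has rank at least $r(\pi)+e(M)$.*
2. *The group $\pi_0\mathrm{Homeo}_0(M\times I)$ has rank at least $r(\pi)+c(\pi)$.*

For example, with $n\ge3$, the lower bounds are:

| $M$ | [OW], smooth only | image of Diff in Homeo | Homeo |
|---|---|---|---|
| $\Sigma(2,3,5)$ | $27$ | $27$ | $27$ |
| $L(n,\pm1)$ | $p_3(n-6)$ | $p_3(n-6)+1$ | $p_3(n-3)$ |
| other $L(n,q)$ | $p_3(n-6)$ | $p_3(n-6)+2$ | $p_3(n-3)$ |

We do not claim that these bounds are sharp, and we obtain nothing for $S^3$ or $\mathbb{RP}^3$.

### Method and credit

The invariant $\lambda$ counts triples of points on a vertical line that are carried to a vertical line. We evaluate it in one universal example, a genus two handlebody, by rewriting it as a triple product of differential forms.

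Counting collinearities goes back to [BCSS]. Using vertical arcs, and discarding the trivial group element to gain topological invariance, are ideas from [BG] and [LXZ]. The surgery is Watanabe's [W1, W2]. Equivariant triple products and their evaluation by an alternating sum follow [KT, Le, W2]. We prove all the properties of these constructions that we need.

The extra terms in Theorem C come from the classical $\rho$-invariant; compare [HJ, KS]. What is new there is that they add to $r(\pi)$, in the topological category too.

## 2. The invariant

Attach an infinite collar to $\partial Y$ to get $Y^+$, with a metric that is a product on the collar. Put $X=Y^+\times\mathbb R$. On $X$ and its universal cover $\tilde X$, write $p$ for the projection to the first factor and $t$ for the height.

Extend $f\in C^{\rm Top}(Y)$ to $X$ by the identity on $\{t\le0\}$ and over the collar, and by $f|_{Y\times1}\times\mathrm{id}$ on $\{t\ge1\}$. Let $\tilde f$ be the lift that is the identity on $\{t\le0\}$. It commutes with $\pi$.

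Let $\tilde C_3$ be the space of triples in $\tilde X$ with distinct images in $X$. For $1,g,h$ distinct, define
$$\mathcal S_{g,h}=\{p(x_1)=g\,p(x_2)=h\,p(x_3),\ \ t(x_1)>t(x_2),\ \ t(x_1)>t(x_3)\}\subset\tilde C_3 .$$
This is a submanifold of codimension 6, co-oriented by the orientation of $Y$. It is closed, since distinct points on a vertical line have distinct heights.

These submanifolds are disjoint and locally finite, and the diagonal action of $\pi$ conjugates the pair $(g,h)$. They therefore give closed submanifolds $\mathcal S_\xi\subset\tilde C_3/\pi$ indexed by $\xi=[1,g,h]\in T(\pi)$. Let $\mathcal S$ be their union.

On the 6-manifold $P_3=Y^+\times\{t_1<t_2<t_3\}$ define
$$\Psi_f:P_3\to\tilde C_3/\pi,\qquad(y,t_1,t_2,t_3)\mapsto\big(\tilde f(\tilde y,t_i)\big)_{i=1,2,3}.$$

**Lemma 2.1.** *The set $\Psi_f^{-1}(\mathcal S)$ is compact. The same holds for compact families of maps $f$.*

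*Proof.* The set is closed. At each of its points, $f(y,t_1)$ is higher than $f(y,t_3)$. This forces $y\in Y$, $t_1>0$ and $t_3<1$. The three points $p\tilde f(\tilde y,t_i)$ are distinct translates of one point, so their distances are bounded below. By uniform continuity of $\tilde f$, so are $t_2-t_1$ and $t_3-t_2$. These bounds are uniform in compact families. ∎

The Thom class of $\mathcal S_\xi$ thus pulls back to an element $\lambda_\xi(f)\in H^6_c(P_3;\mathbb Z)=\mathbb Z$, which is zero for all but finitely many $\xi$. Set
$$\lambda(f)=\sum_\xi\lambda_\xi(f)\,\xi .$$
By Lemma 2.1 this depends only on the topological isotopy class of $f$. It vanishes if $f$ preserves heights.

**Lemma 2.2.** *$\lambda$ is a homomorphism.*

*Proof.* Translate $f$ upward by 1 to get $f^\uparrow$. Lemma 2.1 applies throughout the translation, so $\lambda(ff')$ can be computed from $f^\uparrow f'$. This map preserves $\{t\le1\}$ and $\{t\ge1\}$. Hence each point of the preimage of $\mathcal S$ has $t_3<1$ or $t_1>1$.

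Points of the first kind contribute $\lambda(f')$. Those of the second kind contribute $\lambda(f)$, after reparametrizing by $f'|_{Y\times1}$. This homeomorphism preserves orientation, and its lift commutes with $\pi$. ∎

Let $\iota:H\to\operatorname{int}Y$ be an orientation-preserving embedding of a compact 3-manifold, and extend $f\in\mathrm{Homeo}_\partial(H\times I)$ by the identity. All counted triples lie over $H$, with labels coming from $\pi_1H$. Therefore
$$\lambda_Y(\iota_*f)=\iota_*\lambda_H(f).\tag{2}$$

## 3. Theta-graph surgery

In §§3–5, homology and cohomology have real coefficients unless others are shown.

### Borromean surgery

Fix $k\in\{1,2\}$. Let $B$ be a point if $k=1$ and $S^1$ if $k=2$. In $D^3$ choose three disjoint subsets:

* the point $T_0=\{0\}$;
* an unknotted proper arc $T_1$;
* a parallel arc $T_2$ if $k=1$, or an interior point $T_2$ if $k=2$.

Let $\nu_j\subset Q=D^3\times I$ be the product of $I$ with a thin tubular neighbourhood of $T_j$. Let $V$ be the exterior of $\nu_0\cup\nu_1\cup\nu_2$. It is a thickening of a wedge $S^2\vee S^1\vee S^k$ of three meridians, called its *leaves*. Let $\alpha_0,\alpha_1,\alpha_2\in H^*(V)$ be the dual classes.

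Write $W=V\cup\nu_0=W_0\times I$, so that $W_0\simeq S^1\vee S^k$. Choose a smooth map $\gamma:I\times B\to\operatorname{int}W_0$ representing the Whitehead product of the two generators. We require $\gamma=0$ near $\partial I\times B$, and also on $I\times *$ if $k=2$. Thus $\gamma$ is a commutator if $k=1$. If $k=2$, it is the difference between the 2-sphere and its translate by the loop. In both cases $\gamma$ is null-homologous.

Let $\nu_0'\subset W\times B$ be the image of $\nu_0\times B$ under $(z,t,b)\mapsto(z+\gamma(t,b),t,b)$. Let $V'\to B$ be its exterior. This translation identifies collars of $\partial V'$ and $\partial V\times B$.

*Surgery on $V$* replaces $V\times B$ by $V'$. Regluing the three tubes to $V'$ gives $Q\times B$ again. So a single surgery in a ball gives a trivial bundle, with a trivialization that is the identity outside $V\cup\nu_0$.

Put $\hat V=V'\cup_\partial-(V\times B)$. A *form on $\hat V$* means a pair of forms on $V'$ and $V\times B$ that agree near the boundary. Such forms, and their analogues on products, give fine resolutions of $\mathbb R$ and so compute cohomology. Integration is $\int_{V'}-\int_{V\times B}$.

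**Lemma 3.1.**

(a) *$H^*(V')$ and $H^*(V\times B)$ restrict injectively onto the same subspace of $H^*(\partial V\times B)$. Hence $H^*(\hat V)\to H^*(V\times B)$ is onto, and a cycle in $\partial V\times B$ bounds in $V'$ exactly when it bounds in $V\times B$.*

(b) *If $\hat\alpha_j\in H^*(\hat V)$ extends the pullback of $\alpha_j$ to $V\times B$, then $\int_{\hat V}\hat\alpha_0\hat\alpha_1\hat\alpha_2=\pm1$, independently of the extensions.*

*Proof.* Represent $\alpha_1,\alpha_2$ by closed forms $a_1,a_2$ pulled back from $W_0$, with disjoint supports missing $\nu_0$. They are dual to discs or arcs joining $T_1,T_2$ to $\partial D^3$.

Since $\gamma$ is null-homologous, $\gamma^*a_j$ is exact relative to $\partial I\times B$. So there are forms $u_j$, compactly supported in $\operatorname{int}W\times B$, such that $a_j'=a_j-du_j$ vanishes near $\nu_0'$. The pairs $(a_j',a_j)$ extend $\alpha_1$ and $\alpha_2$.

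Next choose a 2-form $a_0$ on $\mathbb R^3$ such that $da_0$ has integral 1 and support very near $0$. Its pullback by $z-\gamma(t,b)$ matches $a_0$ near the tubes $\nu_0'$, $\nu_0$ and near $t=0,1$.

Near $\partial W_0\times I\times B$, the difference of these two forms is closed. Its periods relative to $t=0,1$ are linking numbers of $\gamma$ with cycles in $\partial W_0$, so they vanish. Correcting by an exact form supported there gives a form $a_0'$ on $W\times B$. The pair $(a_0',a_0)$ extends $\alpha_0$, and $da_0'$ is a Thom form of $\nu_0'$.

The meridians lie in $\partial V$. By Alexander duality they form a basis of the reduced homology of $V$ and of each fibre of $V'$. The Leray–Hirsch theorem now gives (a).

We have $a_1a_2=0$ and $a_1'a_2'=d(a_1u_2-u_1a_2')$. Stokes' theorem, followed by restriction to the core of $\nu_0'$, gives
$$\int_{\hat V}\hat\alpha_0\hat\alpha_1\hat\alpha_2=\int_{W\times B}a_0'a_1'a_2'=\pm\int_{I\times B}du_1\,u_2=\pm\int_{I\times B}u_1\,\gamma^*a_2=\pm1 .$$
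For the last equality, $\gamma$ covers the generator $S^k$ twice with opposite signs, once where $u_1=1$ and once where $u_1=0$.

Finally, by (a), the difference of two extensions of $\alpha_j$ vanishes on $V'$. It therefore comes from $H^*(V\times B,\partial)$. Its product with the other two classes is zero, because their product vanishes on $V\times B$. ∎

### The universal theta diffeomorphism

Until the end of §5, $Y=H$ is a genus two handlebody. Write $\operatorname{int}H=U_1\cup U_2$, where the $U_i$ are open balls meeting in three disjoint balls $O_1,O_2,O_3$.

Fix lifts $\tilde U_1,\tilde U_2$. Let $k_j\in\pi$ be the element for which $\tilde U_1\cap k_j\tilde U_2$ lies over $O_j$. Then $k_2k_1^{-1}$ and $k_3k_1^{-1}$ freely generate $\pi$.

In a small ball in $O_j\times(0,1)$ place a Hopf link $(\ell_{1j},\ell_{2j})$. The dimensions of its components are $(1,2)$ for $j=1,2$ and $(2,1)$ for $j=3$.

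Join $\ell_{i1},\ell_{i2},\ell_{i3}$ by a tree in $U_i\times(0,1)$ that avoids the interiors of their standard spanning discs. Thicken to get disjoint submanifolds $V_1,V_2$. Adding the thickened spanning discs to $V_i$ gives a ball $Q_i\subset U_i\times(0,1)$, and $(Q_i,V_i)$ is a copy of the model with $k=i$. We let $\nu_0$ correspond to the leaf $\ell_{13}$ in $V_1$ and to $\ell_{21}$ in $V_2$.

For $J\subset\{1,2\}$, let $E^J\to S^1$ be obtained from $X\times S^1$ by surgery on the $V_i$ with $i\in J$. The surgery on $V_1$ is constant over $S^1$. Write $X^1$ for its fibre, identified with $X$ as above.

The bundles $E^\emptyset,E^1,E^2$ are trivial relative to the complement of $H\times I$. Let $\theta\in\mathrm{Diff}_\partial(H\times I)$ be the monodromy of $E^{12}$.

**Lemma 3.2** (compare Teichner's observation in [W2], and [BW]). *$\theta$ is smoothly pseudo-isotopic to the identity.*

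*Proof.* The identification $X^1\cong X$ fixes $\ell_{21}$, so this sphere is unknotted in $X^1$. Hence $X^1\times I$ is built from a 1-handle and a cancelling 2-handle with belt sphere $\ell_{21}$.

The middle level is obtained by cutting $X^1$ along the side $S^2\times I\subset\partial V_2$ of $\nu_0$ and inserting two copies of $\nu_0$. Their union is the attaching region of the 2-handle.

Vary the attaching map over $S^1$ by replacing the copy adjacent to $V_2$ with $\nu_0'$. The result is an $(X^1\times I)$-bundle that is trivial on the bottom and outside $H\times I$, and has $E^{12}$ on top. Its monodromy is the required pseudo-isotopy. ∎

## 4. The invariant as a triple product

Let $E$ be a bundle over a point or $S^1$, with fibre $X=H^+\times\mathbb R$. Its structure group is the group of diffeomorphisms supported in the interior of $H\times I$. Let $\tilde E$ be the associated $\tilde X$-bundle.

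Let $N$ be the fibrewise square of $E$, with diagonal $\Delta$. Put $K(E)=N\setminus\Delta$, and let $\tilde K(E)$ be its $\pi\times\pi$-cover. The map $\tau$ exchanges the two points.

For a form $\xi$ on $\tilde K(E)$, put $\xi_g=(1\times g)^*\xi$ and $\bar\xi=\tau^*\xi$. Call $\xi$ *equivariant* if it is invariant under the diagonal action of $\pi$ and the supports of the $\xi_g$ are locally finite. Equivariant forms are the forms on $K(E)$ with values in the local system $\mathcal L$ with fibre $\mathbb R[\pi]$. This local system extends over $N$.

Fix $0<\delta<1$ small enough that $d(y,gy)>2\delta$ whenever $g\ne1$. On $\tilde X\times\tilde X$ minus its diagonal, let $\omega$ be a $\pi$-invariant Thom form of $\{p(x)=p(x'),\ t(x)>t(x')\}$. We choose it with support in the tube
$$t(x)>t(x'),\qquad d(px,px')\le\delta\min\big(1,t(x)-t(x')\big).$$
The closed 3-forms $\omega_g$ and $\bar\omega_g$, for $g\in\pi$, have pairwise disjoint supports.

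For $R\ge1$, let $H_R$ be $H$ together with a collar of length $R$. Put
$$X_-=\{t<-R\}\cup\{p\notin H_R\},\qquad X_+=\{t>1+R\}\cup\{p\notin H_R\},$$
$$A_R=\{(x,x')\in N:\ x\in X_-\text{ or }x'\in X_+\}.$$
"At infinity" means over $A_R$ for some $R$. The form $\omega$ vanishes near those pairs in $A_R$ that have a point over $H\times I$. It is therefore defined at infinity for every $E$.

**Lemma 4.1.** *A closed equivariant 3-form that vanishes at infinity has an equivariant primitive that vanishes at infinity.*

*Proof.* Both inclusions $X_\pm\subset X$ are homotopy equivalences. Hence so is $A_R\subset N$, and $H^*(N,A_R;\mathcal L)=0$. Excision and the Thom isomorphism give
$$H^3(N\setminus\Delta,A_R\setminus\Delta;\mathcal L)\cong H^4\big(N,A_R\cup(N\setminus\Delta);\mathcal L\big)\cong H^0(\Delta,\Delta\cap A_R;\mathcal L)=0 .$$
The claim follows, after increasing $R$. ∎

A *propagator* is a closed equivariant 3-form $\Omega$ with two properties:

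* $\Omega=\omega$ at infinity;
* the forms $\Omega_g$ with $g\ne1$ all vanish on a common neighbourhood of the diagonal of $\tilde E$.

Given three propagators on $E\to S^1$, define
$$\mathcal I(E)=\int_{K(E)}\ \sum_{a,b,c\text{ distinct}}\bar\Omega_a\,\Omega'_b\,\Omega''_c\ [a,b,c]\ \in\mathbb R[T(\pi)].$$
The sum is $\pi\times\pi$-invariant, so it descends to the 9-manifold $K(E)$.

**Lemma 4.2.** *The integrand has compact support, and $\mathcal I(E)$ is independent of the three propagators.*

*Proof.* Take $R$ large. For $a\ne b$, the product $\bar\Omega_a\Omega'_b$ vanishes on each of the following sets:

* near $\Delta$, by the second property of propagators;
* on $A_R\cap\tau A_R$, where it equals $\bar\omega_a\omega_b$;
* on $A_R\setminus\tau A_R$, where $t(x)<t(x')$ and so $\Omega'_b=\omega_b=0$;
* on $\tau A_R\setminus A_R$, by symmetry.

The remaining set is relatively compact in $K(E)$.

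By Lemma 4.1, changing a propagator adds $d\xi$, with $\xi$ vanishing at infinity. If $\Omega'$ or $\Omega''$ changes, the integrand changes by the differential of a compactly supported form, by what we just showed.

If $\Omega$ changes, the primitive is $\sum\bar\xi_a\Omega'_b\Omega''_c[a,b,c]$. It vanishes near $\Delta$ and on $\tau A_R$. It also vanishes on $A_R$, where $\omega_b\omega_c=0$. In each case Stokes' theorem applies. ∎

**Proposition 4.3.** *If $E$ is the mapping torus of $f$, then propagators exist and $\mathcal I(E)=\pm\lambda(f)$.*

*Proof.* Put $F=\tilde f\times\tilde f$. By Lemma 4.1, $F^*\omega-\omega=d\eta$ with $\eta$ vanishing at infinity.

*Step 1: normalizing $\eta$.* A small punctured neighbourhood of the diagonal is homotopy equivalent to an $S^3$-bundle over $X$. There $(\eta_g)_{g\ne1}$ is a closed 2-form with coefficients in $\mathbb R[\pi\setminus1]$, supported over a compact subset of $X$. By the Gysin sequence its class lies in
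$$H^2_c(X;\mathbb R[\pi\setminus1])\cong H_2(X;\mathbb R[\pi\setminus1]).$$
This group is zero, because $X$ is homotopy equivalent to a graph. Subtracting the differential of a cut-off primitive, we may assume that the $\eta_g$ with $g\ne1$ vanish near the diagonal.

*Step 2: computing $\mathcal I$.* Let $\varphi:[0,1]\to[0,1]$ be $0$ near $0$ and $1$ near $1$. Then $\omega+d(\varphi\eta)$ is a propagator on the mapping torus.

Use three such functions, increasing on disjoint intervals, so that $\Omega''$ changes first, then $\Omega'$, then $\Omega$. The first interval contributes zero because $\bar\omega_a\omega_b=0$. The last contributes zero because $F^*(\omega_b\omega_c)=0$. Unfolding the sum over $a$, the middle interval gives
$$\mathcal I(E)=\pm\int_{\tilde K(X)/\pi}\bar\omega\,\kappa,\qquad\kappa=\sum_{1,g,h\text{ distinct}}\eta_g\,F^*\omega_h\,[1,g,h].$$

The form $\bar\omega$ is a Thom form of the submanifold $P_2=H^+\times\{t_1<t_2\}$ of vertical pairs. On the tube around $P_2$ we have
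$$d\kappa=-\sum\omega_g\,F^*\omega_h\,[1,g,h]=0 .$$
The support of $\kappa$ meets the closed tube in a compact set, since $\kappa$ vanishes at infinity and near the diagonal. Hence $\mathcal I(E)=\pm\int_{P_2}\kappa$.

*Step 3: computing $\lambda$.* For $g\ne1$, the form $\eta_g$ restricted to vertical pairs satisfies $d\eta_g=F^*\omega_g$. It is supported over a compact subset of $P_2$ that is independent of $g$.

Let $q_2,q_3:P_3\to P_2$ retain $(t_1,t_2)$ and $(t_1,t_3)$ respectively. The form $\omega_g(x_1,x_2)\,\omega_h(x_1,x_3)$ is a Thom form of $\mathcal S_{g,h}$. The proof of Lemma 2.1 applies also to the tubes that support these forms. Thus
$$\lambda(f)=\pm\int_{P_3}\sum q_2^*F^*\omega_g\;q_3^*F^*\omega_h\,[1,g,h]=\pm\int_{P_3}d\Big(\sum q_2^*\eta_g\;q_3^*F^*\omega_h\,[1,g,h]\Big).$$
The last primitive has compact support in $H^+\times\{t_1<t_2\le t_3\}$. On the boundary $t_2=t_3$ it equals $\kappa$. So $\lambda(f)=\pm\int_{P_2}\kappa$. ∎

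## 5. Evaluation on $\theta$

We construct compatible propagators on the four bundles $E^J$. We use the following standard fact twice. If a closed form is defined near a closed subset and its class extends to the whole space, then it agrees near that subset with a global closed form.

### One surgery

Drop the index $i$ and put $G=U\times\mathbb R\cong\mathbb R^4$. Choose a ball $D\subset U\times(0,1)$ with $Q$ in its interior. Take $\delta$ smaller than the distance from $p(D)$ to the complement of $U$.

Let $G'\to B$ be the result of surgery on $V$. Since $D$ is contractible, there is a smooth map $q:G'\to G$ that is the projection outside $V'$ and sends $V'$ into $D$.

In the fibrewise square of $G'$, let $\bar{\mathcal O}$ be the open set of pairs that have both points outside $V'$, or at least one point outside the surgered ball $D'$. Put $\mathcal O=\bar{\mathcal O}\setminus\Delta$. Identifying $G$ with a lift in $\tilde X$, the form $(q\times q)^*\omega$ is defined on $\mathcal O$.

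**Lemma 5.1.** *The class of $(q\times q)^*\omega$ extends to the fibrewise configuration space $K(G')$.*

*Proof.* Since $K(G')\simeq S^3\times B$, it has a class that agrees with $(q\times q)^*\omega$ on a small sphere linking the diagonal. We show that the two classes agree on all of $H_3(\mathcal O)$.

By the Gysin sequence, $H_3(\mathcal O)$ is generated by this sphere together with any cycles in $\mathcal O$ that generate $H_3(\bar{\mathcal O})$.

The pairs with at least one point outside $D'$ form a space homotopy equivalent to $S^7\times B$. By excision, $H_3(\bar{\mathcal O})$ therefore injects into
$$H_3\big((G\setminus V,G\setminus D)\times(G\setminus V,G\setminus D)\times B\big).$$
Since $G\setminus D\simeq S^3$, the Künneth formula shows that $H_3(\bar{\mathcal O})$ is generated by products $z\times z'\times b$. Here $z,z'$ are cycles of dimension 1 or 2 in $G\setminus V$, and $b$ is a point or $B$.

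By Mayer–Vietoris in $\mathbb R^4$, we may put $z$ and $z'$ on two disjoint parallel copies of $\partial V$, with $z$ on the inner copy and bounding inside it. By Lemma 3.1(a), $z\times b$ also bounds inside that copy after surgery.

So $z\times z'\times b$ is null-homologous in both $K(G)\times B$ and $K(G')$. Both classes vanish on it. ∎

Enlarge $V$ and $D$ by thin collars, and extend $(q\times q)^*\omega$ over $K(G')$. Use this extension for pairs in a common lift of $G'$, and use $(q\times q)^*\omega$ for all other pairs. This gives propagators $\Omega^i$ on $E^i$, for $i=1,2$, such that:

(i) $\Omega^i=\omega$ near all pairs with neither point over $\operatorname{int}V_i'$;

(ii) $\Omega^i=0$ if one point is in a lift of $V_i'$ and the other is outside the corresponding lift of $G_i'$.

Put $\Omega^\emptyset=\omega$.

### Two surgeries

Define $\Omega^{12}=\Omega^1$ where neither point lies over $\operatorname{int}V_2'$, and $\Omega^{12}=\Omega^2$ where neither lies over $\operatorname{int}V_1'$. These definitions agree on the overlap by (i). It remains to treat pairs with one point over each $V_i'$.

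Lift $V_i$ to $\tilde U_i\times\mathbb R$. For each $g\in\pi$, the forms $\Omega_g^\emptyset,\Omega_g^1,\Omega_g^2$ define a closed form near
$$\big(\hat V_1\times(V_2\times S^1)\big)\cup\big(V_1\times\hat V_2\big)\ \subset\ \hat V_1\times\hat V_2 .$$
By Lemma 3.1(a) and Künneth, the cohomology of $\hat V_1\times\hat V_2$ relative to this subset injects into its absolute cohomology. So restriction to the subset is onto, and the form extends.

Use the extension as $\Omega_g^{12}$ on $V_1'\times V_2'$. For $g\notin\{k_1,k_2,k_3\}$ the given forms vanish by (ii), and we take the zero extension. Treat the forms $\bar\Omega_g$ in the same way; this defines $\Omega^{12}$ for the opposite order of the two points.

The result is a propagator $\Omega^{12}$ on $E^{12}$. Let $w_g,\bar w_g\in H^3(\hat V_1\times\hat V_2)$ be the classes given by the four forms $\Omega^J_g$ and the four forms $\bar\Omega^J_g$ respectively.

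**Lemma 5.2.** *Let $\alpha_{ij}\in H^*(V_i)$ be dual to $\ell_{ij}$. There are signs $\epsilon_j$ such that each of $w_{k_j}$ and $\bar w_{k_j}$ has the form $\epsilon_j\,\hat\alpha_{1j}\times\hat\alpha_{2j}$, for some extensions $\hat\alpha_{ij}$ as in Lemma 3.1(b). All other $w_g$ and $\bar w_g$ vanish.*

*Proof.* By Lemma 3.1(a), the inclusion $V_i\times B_i\subset\hat V_i$ is an isomorphism on $H_0$ and $H_1$. By Künneth, $w_g$ is therefore determined by its slant products with three kinds of cycles: points, circle leaves, and $\mathrm{pt}\times S^1\subset V_2\times S^1$.

By (i) and (ii), the pair $(\Omega^1,\omega)$ gives a closed form on $\hat V_1\times(G_1\setminus V_1)$ that extends by zero to $\hat V_1\times(\tilde X\setminus V_1)$. The slant product with a cycle in $gV_2\times S^1$ thus depends only on the class of its projection in $H_*(\tilde X\setminus V_1)$.

This slant product vanishes for a point, which can be moved outside $G_1$. It vanishes for $\mathrm{pt}\times S^1$, whose projection is constant. By Alexander duality in the contractible manifold $\tilde X$, it vanishes for any circle not linking the sphere leaf of $V_1$. The same argument applies with $V_1$ and $V_2$ exchanged.

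The only remaining slant product occurs for $g=k_j$ and the circle in the $j$-th Hopf link. On the unsurgered half, it is the class dual to the linked sphere, multiplied by $\int_{\ell_{1j}\times k_j\ell_{2j}}\omega=\pm1$. This proves the claim for $w_g$.

The argument for $\bar w_g$ is identical. The signs agree because $\bar\omega$ and $\omega$ are cohomologous on $\tilde X\times\tilde X$ minus its diagonal: the antipodal map of $S^3$ has degree 1. ∎

**Proposition 5.3.** *Up to an overall sign, $\lambda(\theta)$ is the right side of (1) with $g_j=k_j$.*

*Proof.* Three of the four bundles are trivial, so Proposition 4.3 gives
$$\pm\lambda(\theta)=\mathcal I(E^{12})-\mathcal I(E^1)-\mathcal I(E^2)+\mathcal I(E^\emptyset).$$
Compute $\mathcal I(E^J)$ using $\Omega^J$ in all three positions. The integrands cancel in pairs unless one point is in $V_1$ and the other in $V_2$, or in their replacements.

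The region with $x$ in $V_1$ and $x'$ in $V_2$ contributes
$$\sum_{a,b,c}\Big(\int_{\hat V_1\times\hat V_2}\bar w_aw_bw_c\Big)[a,b,c]=\epsilon\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\,[k_{\sigma1},k_{\sigma2},k_{\sigma3}],$$
where $\epsilon=\pm1$. Here we used Lemmas 5.2 and 3.1(b), and the fact that classes of degree 3 anticommute.

For the other region, apply $\tau$. It preserves orientation because the fibres have even dimension, and it satisfies $\tau^*\Omega_g=\bar\Omega_{g^{-1}}$. The contribution is
$$\sum_{a,b,c}\Big(\int_{\hat V_1\times\hat V_2}w_{a^{-1}}\bar w_{b^{-1}}\bar w_{c^{-1}}\Big)[a,b,c]=\epsilon\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\,[k_{\sigma1}^{-1},k_{\sigma2}^{-1},k_{\sigma3}^{-1}],$$
with the same $\epsilon$. ∎

## 6. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Replace $\theta$ by its inverse if necessary, so that the sign in Proposition 5.3 is $+$.

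Now let $Y$ be arbitrary. By thickening an embedded graph, choose an orientation-preserving embedding $\iota:H\to\operatorname{int}Y$ with $\iota_*(k_jk_1^{-1})=g_jg_1^{-1}$. Set $\theta(g_1,g_2,g_3)=\iota_*\theta$. It is pseudo-isotopic to the identity by Lemma 3.2.

The right side of (1) is unchanged by simultaneous translation of the $g_j$. So (1) follows from (2) and Proposition 5.3. ∎

**Proof of Corollary B.** The map $[a,b,c]\mapsto\frac1{12}\,a\wedge b\wedge c\in\mathcal A(\pi)$ sends (1) to $g_1\wedge g_2\wedge g_3$. Choosing triples that form a basis of $\mathcal A(\pi)$ gives the subgroup $\mathbb Z^{r(\pi)}$.

Each group in the statement maps to $\pi_0C^{\rm Top}(Y)$, with image containing the theta classes. For pseudo-isotopies of $Y\times I$, the map is restriction to the top. The image under $\lambda$ is a subgroup of a free abelian group and has rank at least $r(\pi)$. It therefore surjects onto $\mathbb Z^{r(\pi)}$. When the source is abelian, the surjection splits.

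It remains to estimate $r(\pi)$. This number counts the orbits of 3-element subsets of $\pi$ whose stabilizer induces no odd permutation. Consider the three quotients $g_i^{-1}g_j$ up to conjugacy and inversion. They form an invariant of the orbit. If they are distinct, the stabilizer induces no nontrivial permutation.

Suppose $\pi$ is infinite. Then it contains an element $x$ of infinite order. In an orientable 3-manifold group, $x^m$ and $x^n$ are conjugate only if $|m|=|n|$ [Sh]. The sets $\{1,x^m,x^{3m}\}$, for $m\ge1$, give $r(\pi)=\infty$.

Suppose $6\le|\pi|<\infty$. By elliptization and the classification of spherical groups [Sc, §4], one of the following applies.

* $\pi$ is cyclic, generated by $x$. Use $\{1,x,x^3\}$.
* $\pi$ is a generalized quaternion 2-group. Use $\{1,x,y\}$, where $x,y$ generate its quotient $\mathbb Z_2^2$.
* $\pi$ has a central involution $z$ and an element $x\ne1$ of odd order. Use $\{1,z,x\}$.

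In each case the three quotients are distinct up to conjugacy and inversion. ∎

## 7. Proof of Theorem C

We use three classical results, for a finite group $\pi$.

**(R1)** A closed oriented topological 5-manifold $N$ with fundamental group $\pi$ has an invariant $\rho(N):\pi\setminus1\to\mathbb C$. For a 6-manifold $Z$ over $B\pi$, the total $\rho$-invariant of $\partial Z$ is the equivariant signature of the $\pi$-cover of $Z$. If $\tilde N$ bounds a smooth, possibly non-free, $\pi$-manifold, then $\rho(N)$ is its equivariant signature minus the fixed-point term of the $G$-signature formula. See [AS, §§6–7] and [Wall, Chapter 14B].

**(R2)** The equivariant signature maps $L_6^s(\mathbb Z\pi)\otimes\mathbb Q$ onto the rational span of the functions $\chi-\bar\chi$. Every element of $L_6^s(\mathbb Z\pi)$ is realized by a normal cobordism rel boundary from a given compact oriented 5-manifold with fundamental group $\pi$ to a simple homotopy equivalent one. See [Wall, Chapters 10 and 13A].

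**(R3)** A 5-dimensional $s$-cobordism rel boundary with finite fundamental group is topologically a product [FQ, Theorem 7.1A].

The homotopy classes rel boundary of self-maps of $M\times I$ fixing the boundary form the group $\pi_1(\mathrm{Map}(M,M),\mathrm{id})$. This is finite by obstruction theory, since $\pi$, $H^2(M;\pi_3M)$ and $H^3(M;\pi_4M)$ are finite and $\pi_2M=0$. So we may ignore the subscript $0$ when computing ranks.

For $f\in\mathrm{Homeo}_\partial(M\times I)$, extend $f$ by the identity to $M\times S^1$. Put
$$N_f=(M\times D^2)\cup_f(M\times D^2),\qquad\rho(f)=\rho(N_f).$$
This depends only on the pseudo-isotopy class of $f$.

It is also additive. Glue three copies of $M\times D^2$ along $M\times S^1$ and thicken, to get a cobordism from $N_f\sqcup N_{f'}$ to $N_{ff'}$. The group $H_3$ of its universal cover is generated by $S^3\times\mathrm{pt}$, which comes from the boundary. So the equivariant signature is zero.

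Thus $\rho$ is a homomorphism on $\pi_0\mathrm{Homeo}_\partial(M\times I)$. By Corollary B, its kernel contains a subgroup of rank $r(\pi)$ represented by diffeomorphisms. It remains to bound the rank of its image.

**Part (2).** Apply (R2) to $M\times I\times I$. The resulting 5-manifold is an $s$-cobordism rel boundary from $M\times I$ to itself, hence a product by (R3). Its union with $M\times D^2$ is therefore $N_f$ for some $f$.

By (R1), $\rho(f)$ is, up to sign, the equivariant signature of the chosen element of $L_6^s(\mathbb Z\pi)$. The functions $\chi-\bar\chi$ vanish at $1$, so their restrictions to $\pi\setminus1$ span a space of dimension $c(\pi)$. This proves (2).

**Part (1).** We may assume $e(M)>0$ and, after conjugating in $O(4)$, that $\pi\subset U(2)$ [Sc, §4]. There are two cases.

* If $e(M)=2$, then $\mathbb C^2=\chi_1\oplus\chi_2$, with $\chi_1,\bar\chi_1,\chi_2,\bar\chi_2$ distinct. Let $m=(m_1,m_2)$ range over $\mathbb Z^2$.
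* If $e(M)=1$, choose the complex structure so that $\mathbb C^2$ is irreducible or a sum of two equal characters. Its character is then non-real. Let $m$ range over the pairs with $m_1=m_2$.

The loop $z\mapsto\operatorname{diag}(z^{m_1},z^{m_2})$ commutes with $\pi$. It defines a height-preserving diffeomorphism $f_m$ of $M\times I$, and $m\mapsto[f_m]$ is a homomorphism.

Up to orientation, $\tilde N_{f_m}$ bounds the disc bundle of $\mathcal O(m_1)\oplus\mathcal O(m_2)\to S^2$. This disc bundle has $H_3=0$.

Let $g\in\pi\setminus\{\pm1\}$ have eigenvalues $e^{i\vartheta_1},e^{i\vartheta_2}$. Neither is $\pm1$, because the action on $S^3$ is free. The fixed set of $g$ is the zero section. Let $x$ generate $H^2(S^2;\mathbb Z)$. By (R1), $\rho(f_m)(g)$ is a nonzero multiple of
$$\Big\langle\prod_{j=1}^2\coth\big(m_jx+\tfrac{i\vartheta_j}2\big),[S^2]\Big\rangle=-2i\cot\frac{\vartheta_1}2\cot\frac{\vartheta_2}2\Big(\frac{m_1}{\sin\vartheta_1}+\frac{m_2}{\sin\vartheta_2}\Big).$$

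So $\rho(f_m)=0$ forces $m_1\sin\vartheta_2+m_2\sin\vartheta_1=0$ for all $g\in\pi$. In the first case, linear independence of characters gives $m=0$. In the second case, $m=0$ because the character of $\mathbb C^2$ is non-real. Hence $\rho$ has rank at least $e(M)$ on diffeomorphisms. ∎

For the table in §1, all characters of $\mathrm{SL}_2(\mathbb F_5)$ are real, and $c(\mathbb Z_n)=\lfloor(n-1)/2\rfloor$. Sorting the partitions of $n$ into three positive parts by whether a part is repeated gives
$$p_3(n-6)+\lfloor(n-1)/2\rfloor=p_3(n-3).$$

## References

[AS] M. Atiyah, I. Singer, *The index of elliptic operators III*, Ann. of Math. 87 (1968).

[BCSS] R. Budney, J. Conant, K. Scannell, D. Sinha, *New perspectives on self-linking*, arXiv:math/0303034.

[BG] R. Budney, D. Gabai, *On the automorphism groups of hyperbolic manifolds*, Int. Math. Res. Not. (2025).

[BW] B. Botvinnik, T. Watanabe, *Families of diffeomorphisms and concordances detected by trivalent graphs*, J. Topol. 16 (2023).

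[Cha] J. C. Cha, *Topological mapping class groups of non-simply connected 4-manifolds*, arXiv:2610.26400.

[FQ] M. Freedman, F. Quinn, *Topology of 4-manifolds*, Princeton, 1990.

[GN] D. Galvin, I. Nonino, *Pseudo-isotopy versus isotopy for homeomorphisms of 4-manifolds*, arXiv:2506.11905.

[HJ] W.-C. Hsiang, B. Jahren, *A remark on the isotopy classes of diffeomorphisms of lens spaces*, Pacific J. Math. 109 (1983).

[KPT] S. Kang, J. Park, M. Taniguchi, *Exotic diffeomorphisms and psc metrics on the 4-sphere*, arXiv:2611.37808.

[KS] S. Kwasik, R. Schultz, *Pseudo-isotopies of 3-manifolds*, Topology 35 (1996).

[KT] G. Kuperberg, D. Thurston, *Perturbative 3-manifold invariants by cut-and-paste topology*, arXiv:math/9912167.

[Le] C. Lescop, *On the cube of the equivariant linking pairing for knots and 3-manifolds of rank one*, arXiv:1008.5026.

[LXZ] J. Lin, Y. Xie, B. Zhang, *Pseudo-isotopies of 3-manifolds with infinite fundamental groups*, arXiv:2602.09454.

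[OW] Y. Ohta, T. Watanabe, *Unstable pseudo-isotopies of spherical 3-manifolds*, arXiv:2303.13877.

[Sc] P. Scott, *The geometries of 3-manifolds*, Bull. London Math. Soc. 15 (1983).

[Sh] P. Shalen, *Three-manifolds and Baumslag–Solitar groups*, Topology Appl. 110 (2001).

[Wall] C. T. C. Wall, *Surgery on compact manifolds*, 2nd ed., AMS, 1999.

[W1] T. Watanabe, *Some exotic nontrivial elements of the rational homotopy groups of Diff(S⁴)*, arXiv:1812.02448; addendum, arXiv:2109.01609.

[W2] T. Watanabe, *Theta-graph and diffeomorphisms of some 4-manifolds*, arXiv:2005.09545.
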